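\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\begin{document}

\title[Virtually convex projective doubles]{Doubles of cusped hyperbolic 3-manifolds are virtually convex projective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every cusped hyperbolic 3-manifold has a finite cover carrying a properly convex projective structure with totally geodesic boundary. Hence its double is virtually convex projective and, up to finite covers, the pieces in Benoist's decomposition of closed convex projective 3-manifolds are exactly the cusped hyperbolic manifolds. Ballas, Danciger, and Lee had obtained such structures under an infinitesimal rigidity hypothesis, which cannot be gained by passing to covers. We also show, without taking covers, that every cusped hyperbolic 3-manifold has non-trivial convex projective deformations.
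\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article determines, up to finite covers, the building blocks of closed convex projective 3-manifolds.

A subset of $\mathbb{RP}^3$ is \emph{properly convex} if it is convex and bounded in some affine chart. A \emph{convex projective manifold} is a manifold of the form $\Omega/\Gamma$, where $\Omega$ is properly convex and $\Gamma$ is a discrete group of projective transformations. Its boundary is \emph{totally geodesic} if it is locally planar. When $\Omega/\Gamma$ is closed, $\Omega$ is called \emph{divisible}.

By a \emph{cusped hyperbolic manifold} we mean a compact, connected, orientable 3-manifold with non-empty boundary whose interior has a complete hyperbolic metric of finite volume. Benoist \cite{Be06} proved that a closed indecomposable convex projective 3-manifold either admits a hyperbolic metric, or is cut by totally geodesic tori and Klein bottles into pieces that admit finite volume hyperbolic metrics. The converse problem was raised by Ballas, Danciger, and Lee \cite{BDL18} and taken up by Blayac and Viaggi \cite{BV}. It has two parts:
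\begin{itemize}
\item \emph{Pieces}: Which cusped hyperbolic manifolds carry a convex projective structure with totally geodesic boundary?
\item \emph{Gluings}: Along which maps can such pieces be assembled?
\end{itemize}

Our main result settles the first part up to finite covers.

\begin{thm}\label{thm:A}
Every cusped hyperbolic manifold $M$ has a finite cover $M'$ that admits convex projective structures with totally geodesic boundary, with holonomy arbitrarily close to the hyperbolic one. The double $DM'$, which is a finite cover of $DM$, admits a convex projective structure.
\end{thm}

\begin{cor}\label{cor:A}
Let $M$ be a compact, connected, orientable 3-manifold with non-empty boundary. Then some finite cover of $M$ is a piece in Benoist's decomposition of a closed indecomposable convex projective manifold if and only if $M$ is a cusped hyperbolic manifold.
\end{cor}

A few comments are in order.
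\begin{itemize}
\item There is no hypothesis on $M$. It need not be arithmetic, contain a totally geodesic surface, or be commensurable with a reflection orbifold.
\item The group $\pi_1(DM')$ divides an irreducible convex set which is not strictly convex. By \cite{Be03} it is Zariski dense in $\SL_4(\R)$.
\item We do not decide whether the cover is ever necessary, and we do not treat gluings other than doubles.
\end{itemize}

\subsection{Known constructions}
Convex projective 3-manifolds with totally geodesic torus boundary have come from three main sources.

{\slshape Reflection groups}. The first examples, due to Benoist \cite{Be06} and Marquis \cite{Ma10}, cover projective Coxeter orbifolds.

{\slshape Bulging}. Blayac and Viaggi \cite{BV} treat a large class of manifolds which are themselves doubles along a totally geodesic surface. Bending along such surfaces also produces other kinds of ends \cite{BM20,Bo19}.

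{\slshape Transversality}. The closest result to ours is \cite[Th.\,1.1 and 1.3]{BDL18}. It gives the conclusion of Theorem~\ref{thm:A}, with $M'=M$, when $M$ is \emph{infinitesimally projectively rigid relative to the boundary} in the sense of Heusener and Porti \cite{HP11}. To state this condition, write
\[
\mf{sl}_4(\R)=\mf{so}(3,1)\oplus V
\]
as $\SO(3,1)$-modules, and define the \emph{interior cohomology} of $M$ with coefficients in a module $E$ by
\[
H^i_!(M;E):=\ker\big(H^i(M;E)\to H^i(\partial M;E)\big).
\]
The condition is $H^1_!(M;V)=0$. It fails, for example, when $M$ contains a closed two-sided embedded totally geodesic surface. Since interior cohomology injects under finite covers, a manifold that fails the condition has no finite cover that satisfies it.

\subsection{Deformations without rigidity}
When $H^1_!(M;V)\ne0$ the deformation problem has a non-zero obstruction space, and it is not clear that there is any convex deformation at all. Our second result provides some, with no cover needed. A \emph{generalized cusp} \cite{CLT18} is a convex projective manifold homeomorphic to $T^2\times[0,\infty)$ with strictly convex boundary.

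\begin{thm}\label{thm:B}
Let $M$ be a cusped hyperbolic manifold with $k$ cusps. There is a germ $(Z,0)$ of real analytic set, of dimension at least $k$, that parametrizes pairwise non-conjugate holonomies $\rho_x$ of convex projective structures on ${\rm int}(M)$ whose ends are generalized cusps. The representation $\rho_0$ is the hyperbolic holonomy, and no other $\rho_x$ is conjugate into $\SO(3,1)$.
\end{thm}

For $H^1_!(M;V)=0$ such families were found in \cite{BDL18} and by Ballas \cite{Ba21}.

\subsection{Towers with constant interior cohomology}
We cannot get rid of the obstruction space by taking covers. We show instead that one can multiply the cusps without enlarging it.

\begin{thm}\label{thm:C}
Every cusped hyperbolic manifold has a tower of finite covers $M_0\leftarrow M_1\leftarrow M_2\leftarrow\cdots$, all regular over $M_0$, such that for every $n$:
\begin{enumerate}
\item The pull-back $H^1_!(M_0;V)\to H^1_!(M_n;V)$ is an isomorphism.
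\item Each boundary torus of $M_{n+1}$ is sent to a different one by some deck transformation of $M_{n+1}\to M_n$.
\end{enumerate}
\end{thm}

\subsection*{Outline}
\begin{itemize}
\item Section~\ref{sec:ideas} presents the ideas of the proofs.
\item Section~\ref{sec:prelim} collects background on cohomology, covers, and flows.
\item Section~\ref{sec:class} builds a cohomology class that vanishes on one cusp and increases along the rest of a pseudo-Anosov flow.
\item Section~\ref{sec:vanishing} uses these classes to prove Theorem~\ref{thm:C}.
\item Section~\ref{sec:deform} solves the deformation problem along the tower.
\item Section~\ref{sec:main} produces the projective structures and concludes.
\end{itemize}

\section{Ingredients of the proofs}\label{sec:ideas}

\subsection{An odd equation}
We use a family of cusp groups, taken from the slice of \cite{BDL18}, which depends on a parameter $c\in\C$. It is parabolic for $c=0$, and for $c\neq0$ it is the holonomy of a totally geodesic torus. Deformations of $M$ with cusp groups in this family are given by the zeros of an analytic germ
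\[
\Psi:H^1(M;V)=\R^{m+k}\to\R^m,\qquad m=\dim H^1_!(M;V).
\]
Projective duality acts by $-1$ on $V$, so $\Psi$ is odd. The Borsuk--Ulam theorem then gives Theorem~\ref{thm:B}.

\subsection{A guiding example}
For Theorem~\ref{thm:A} we need a zero at which the parameter of \emph{every} cusp is non-zero. Oddness and symmetry do not suffice for this. For odd $k$ the polynomial $c_1c_2\cdots c_k$ is odd and symmetric, and each of its zeros has a vanishing coordinate.

The degree of this example grows with $k$. That cannot happen along the tower of Theorem~\ref{thm:C}, where each equation extends the previous one and the number $m$ of equations is fixed. We apply the classical local parametrization of analytic sets to the whole tower at once, and find a zero at some level which is a smooth point of the zero set at the next level. Deck transformations then force the zero set to have tangent directions that open all the cusps. This step is in the spirit of Birch's theorem on odd forms \cite{Bi57} and of the inverse limit rings of Erman, Sam, and Snowden \cite{ESS19}.

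\subsection{Multiplying cusps}
Cyclic covers dual to a fibration have bounded cohomology, but they also have boundedly many cusps. To multiply a cusp we need a class $\chi$ that vanishes on it.

We obtain $\chi$ in a finite cover by subtracting a sparse family of quasi-Fuchsian surfaces from a fibered class. It still increases along the suspension flow away from the chosen cusp. Pushing an interior cohomology class backwards along the flow concentrates it on the unstable leaves of that cusp. There it must solve a linear system given by the homoclinic orbits of least $\chi$-weight, and we choose the cover so that this system is invertible.

The relation between cohomology classes and flows goes back to Fried \cite{Fr82}. Finite covers were used to isolate orbits of a pseudo-Anosov flow by Liu \cite{Li20}. Our ping-pong is of the kind found in Baker and Cooper \cite{BC08}.

\section{Cohomology, covers, and flows}\label{sec:prelim}

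Let $M$ be a cusped hyperbolic manifold with group $\Gamma<\SO_0(3,1)$, and let $d$ be the distance in $\HH^3$. Choose disjoint horoballs $B_p$ at the parabolic points $p$, equivariantly, and let $X$ be the complement of their interiors. We identify $M$ with $X/\Gamma$, and write $\Gamma_p\simeq\Z^2$ for the stabilizer of $p$.

\subsection{Cohomology}
Put $\mf g=\mf{sl}_4(\R)$ and $\mf h=\mf{so}(3,1)$. Let $\theta$ be the involution of $\SL_4(\R)$ given by the inverse of the Lorentzian adjoint. It acts by $1$ on $\mf h$ and by $-1$ on $V$. The module $V\otimes\C={\rm Sym}^2\C^2\otimes\overline{{\rm Sym}^2\C^2}$ is irreducible, and $V^{\Gamma_p}$ is a line.

The Killing form makes $\mf h$ and $V$ self-dual. For either module $E$, Poincar\'e duality shows that $H^2_!(M;E)$ is dual to $H^1_!(M;E)$, and that the image of $H^1(M;E)$ in $H^1(\partial M;E)$ is Lagrangian. For a boundary torus $T$ it gives $\dim H^1(T;V)=2$ and $\dim H^1(T;\mf h)=4$.

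\begin{fact}[Infinitesimal rigidity, see \cite{MP12}]\label{fact:rigid}
Choose a non-trivial element $\mu_T\in\pi_1(T)$ in each boundary torus. Then $H^1(M;\mf h)\to\bigoplus_TH^1(\langle\mu_T\rangle;\mf h)$ is injective.
\end{fact}

\subsection{Finite covers}

\begin{fact}[Wise \cite{Wi21}, Agol \cite{Ag08}]\label{fact:lerf}
Some finite cover of $M$ fibers over the circle, and every finitely generated subgroup $J<\Gamma$ is separable. In particular, if $J$ acts cocompactly on a closed set $\mc K\subset X$ and $R>0$, then $J$ lies in a finite index subgroup $\Gamma_1$ with $d(\mc K,\gamma\mc K)>R$ for all $\gamma\in\Gamma_1\smallsetminus J$.
\end{fact}

\begin{fact}[{Cooper--Futer \cite[Th.\,1.2]{CF19}}]\label{fact:CF}
Every parabolic element of $\Gamma$ has a non-trivial power in a quasi-Fuchsian surface subgroup of $\Gamma$.
\end{fact}

Let $\Gamma(N)$ be the normal subgroup generated by the $N$-th powers of all parabolic elements. Call $H<\Gamma$ \emph{cusped Schottky} at $p$ if it is geometrically finite, is the free product of $\Gamma_p$ and a free group, and has all its parabolic elements conjugate in $H$ into $\Gamma_p$.

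\begin{fact}\label{fact:fill}
Let $H$ be cusped Schottky at $p$. For all sufficiently divisible $N$:
\begin{enumerate}
\item The group $\Gamma/\Gamma(N)$ is hyperbolic and virtually compact special, and $\Gamma(N)\cap\Gamma_q=\Gamma_q^N$ for all $q$ \emph{(\cite{Os07}, \cite[Th.\,15.6 and 17.14]{Wi21}; see also \cite{Ei19})}.
\item The image of $H$ in $\Gamma/\Gamma(N)$ is quasi-convex, and $H\cap\Gamma(N)$ is the normal closure of $\Gamma_p^N$ in $H$ \emph{(\cite[\S4]{AGM09})}.
\end{enumerate}
Moreover, a quasi-convex subgroup of a compact special hyperbolic group is a retract of a finite index subgroup \emph{(\cite{HW08})}.
\end{fact}

Compact special groups are torsion-free. So the preimage in $\Gamma$ of a compact special finite index subgroup of $\Gamma/\Gamma(N)$ meets each $\Gamma_q$ in exactly $\Gamma_q^N$.

\subsection{The suspension flow}
From here to the end of Section~\ref{sec:vanishing} we assume that $M$ fibers, with class $\psi:\Gamma\to\Z$. The monodromy is pseudo-Anosov, with dilatation $\lambda>1$. Let $O$ be the universal cover of the punctured fiber, and let $\bar O$ be obtained by blowing up the punctures. We identify $X$ with $\bar O\times\R$ so that
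\[
\gamma(z,t)=(\gamma z,t+\psi(\gamma)).
\]
Put $h(z,t)=t$. The \emph{orbits} are the lines $\{z\}\times\R$ with $z\in O$.

The slice $O\times\{t\}$ has a singular flat metric $d_t$, in which unstable lengths are scaled by $\lambda^t$ and stable lengths by $\lambda^{-t}$. This family of metrics is $\Gamma$-invariant. The completion of $O$ is obtained by adding the parabolic points. It is CAT(0), and its geodesics do not depend on $t$. The leaves issuing from a parabolic point $p$ are the \emph{prongs} at $p$. The following is standard \cite{FLP}.

\begin{fact}\label{fact:pA}
\leavevmode
\begin{enumerate}
\item A prong never reaches a singular point or a second parabolic point. Stable and unstable prongs at $p$ alternate in a sequence indexed by $\Z$, on which $\Gamma_p$ acts by translations with finitely many orbits. Their common stabilizer is generated by a primitive element $\alpha_p\in\Gamma_p$ with $\psi(\alpha_p)>0$.
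\item Two consecutive prongs bound a flat region $\{x,y\ge0,\ xy<\epsilon\}$ on which $\alpha_p$ acts diagonally with determinant $1$. Hence a neighborhood of a stable prong which is invariant under a non-trivial power of $\alpha_p$ contains a one-sided neighborhood of each point of the two adjacent unstable prongs.
\item In a finite cover of the fiber, a given unstable segment meets every sufficiently long stable segment.
\end{enumerate}
\end{fact}

A \emph{connection} from $p$ to $q$ is a point of $O$ lying on an unstable prong at $p$ and on a stable prong at $q$. In the completion, $p$ and its unstable prongs form a convex set, and so do $q$ and its stable prongs. Their intersection is convex and contains no segment. Hence there is at most one connection from $p$ to $q$, and none if $p=q$.

\begin{lemma}\label{lem:flow}
There is a constant $C$ such that the following hold, together with their analogues for stable prongs.
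\begin{enumerate}
\item We have $|h(x)-h(y)|\le Ce^{d(x,y)/2}$ for all $x,y\in X$.
\item If $d((z,t),B_p)$ is bounded along a sequence $t\to-\infty$, then $z$ lies on an unstable prong at $p$. For such $z$ the distance tends to $0$.
\item Suppose there is a connection from $p$ to $q$. If $x,y\in X$ are within distance $1$ of two points met in this order by the geodesic from $p$ to $q$, then $h(y)\ge h(x)-C$.
\item Let $I$ be a compact segment of an unstable prong at $p$. The points $q$ with a connection from $p$ to $q$ in $I$ form a relatively compact subset of $\partial\HH^3\smallsetminus\{p\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Property (1)}. Replacing the chords of horoballs in $[x,y]$ by horospherical arcs gives a path in $X$ of length at most $2\sinh(d(x,y)/2)$. By cocompactness $h$ is coarsely Lipschitz for the path metric of $X$.

{\bf Property (2)}. The function $(z,t)\mapsto d_t(z,p)$ is $\Gamma_p$-invariant, so it is bounded on the points of $X$ within a given distance of $B_p$. If it stays bounded as $t\to-\infty$, the flat geodesic from $p$ to $z$ has no stable component, so it lies in an unstable prong. The last assertion follows from Fact~\ref{fact:pA}(2).

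For the other two properties we use an argument of Floyd \cite{Fl80}. Let $x\in X$ be within distance $r$ of the hyperbolic segment from $(z,t_1)$ to $(z,t_2)$. We claim that the distance $D$ from $x$ to $\{z\}\times[t_1,t_2]$ is bounded in terms of $r$. By (1), a piece of orbit of duration at most $1$ at time $t$ is seen from $x$ under an angle
\[
O\big(\min\{e^{-D},|t-h(x)|^{-2}\}\big).
\]
These angles add up to $O(e^{-D/2})$. For large $D$, the angle at $x$ between the two endpoints is bounded below in terms of $r$. This proves the claim.

{\bf Property (3)}. The orbit of the connection $z$ converges to $p$ and $q$ in $\overline{\HH}{}^3$. By the claim $x$ is uniformly close to some $(z,t)$. Then $y$ is uniformly close to the ray from $(z,t)$ to $q$, hence to some $(z,t')$ with $t'\ge t$.

{\bf Property (4)}. Let $z\in I$ be the connection, and let $x$ be the point where the geodesic $(p,q)$ meets $\partial B_p$. The ray from $(z,0)$ to $q$ passes at bounded distance from $x$. So $x$ is at bounded distance from some $(z,t)$ with $t\ge0$. Then $d_t(z,p)=\lambda^td_0(z,p)$ is bounded, so $t$ is bounded and $x$ stays in a compact set.
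\end{proof}

\section{A class that isolates a cusp}\label{sec:class}

For a parabolic point $p$, set
\[
V^p:=\ker(1-\alpha_p)\subset V\qquad\text{and}\qquad V_p:=V/(1-\alpha_p)V.
\]
As $\alpha_p$ is unipotent, replacing it by a non-trivial power does not change these spaces. This section is devoted to the following statement.

\begin{prop}\label{prop:class}
There is a finite index normal subgroup $\Gamma_0<\Gamma$ with the following property. Let $p$ be a parabolic point and $P=\Gamma_0\cap\Gamma_p$. Then there exist
\begin{itemize}
\item elements $g_1,\dots,g_s$ and a finite index subgroup $\Gamma_1<\Gamma_0$ containing $H=\langle P,g_1,\dots,g_s\rangle$,
\item a homomorphism $\chi:\Gamma_1\to\Z$ vanishing on $P$, and a locally bounded function $h_\chi:X\to\R$ with $h_\chi(\gamma x)=h_\chi(x)+\chi(\gamma)$ for $\gamma\in\Gamma_1$,
\end{itemize}
such that, with $S=\Gamma_1p$ and $\ell(\gamma p)=\chi(\gamma)$:
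\begin{enumerate}
\item For some $C$ we have $h_\chi(z,t')\ge h_\chi(z,t)-C$ whenever $t'\ge t$. Moreover $h_\chi(z,t)\to-\infty$ as $t\to-\infty$, unless $z$ lies on an unstable prong at a point of $S$.
\item The group $H=P*\langle g_1\rangle*\dots*\langle g_s\rangle$ is cusped Schottky in $\Gamma_0$.
\item There are representatives $\sigma_1,\dots,\sigma_s$ and $\tau_1,\dots,\tau_s$ of the $P$-orbits of unstable and stable prongs at $p$ such that $\sigma_j$ meets $g_j\tau_j$, and the natural map $V^p\to V_{g_jp}$ is an isomorphism.
\item We have $\chi(g_j)>0$. Every connection from $q\in S$ to $q'\in S$ which is not a $\Gamma_1$-translate of some $\sigma_j\cap g_j\tau_j$ satisfies $\ell(q')-\ell(q)>\max_j\chi(g_j)$.
\end{enumerate}
\end{prop}

We call $\ell(q)$ the \emph{level} of $q$. The $\Gamma_1$-translates of the connections $\sigma_j\cap g_j\tau_j$ are the \emph{short connections}.

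Since $\Gamma_0$ will be normal, it is enough to treat one point $p$ in each of the finitely many $\Gamma$-orbits. We use the upper half-space model with $p=\infty$ and $\partial B_p$ at height $1$.

\subsection{The group $\Gamma_0$}
Let $\delta_0$ generate $\Gamma_p\cap\ker\psi$. By Fact~\ref{fact:CF}, a power of $\delta_0$ lies in a quasi-Fuchsian subgroup $\Lambda$. We may assume that $\Lambda$ preserves both components of its domain of discontinuity. Its limit set, with $\infty$ removed, lies in a strip parallel to $\delta_0$ and separates the two sides of the strip.

Choose a compact segment on one prong in each $\Gamma_p$-orbit of prongs at $p$. By Lemma~\ref{lem:flow}(4) there is a disc $D\subset\C$ containing every point connected to or from $p$ through one of these segments.

Let $N$ be large, and put $P=\Gamma_p^N$. There are $s$ orbits of unstable prongs under $P$, for some $s$, and as many orbits of stable prongs. For each of these $2s$ orbits we choose a translate $\pi I$ of one of our segments, with $\pi\in\Gamma_p$, that lies on a prong of the orbit. We can do this so that:
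\begin{equation}\label{eq:sep}
\begin{array}{c}
\text{the $P$-translates of the $2s$ discs $\pi D$ and of the strip}\\
\text{are at mutual distance at least $10$.}
\end{array}
\end{equation}
Indeed, complete $\alpha_p$ to a basis $(\alpha_p,\beta)$ and write $\pi=\alpha_p^a\beta^b$. The orbit determines $I$ and $b\in\Z/N$, while $a\in\Z/N$ is free. Two discs conflict only if the difference of their exponents is bounded modulo $N$. A disc conflicts with the strips only if $\psi(\pi)$ is at bounded distance from $N\psi(\Gamma_p)$. So when the choices are made one at a time, the number of forbidden values of $a$ is bounded independently of $N$.

Call the chosen segments $I_j\subset\sigma_j$ and $I_j'\subset\tau_j$. Take $N$ sufficiently divisible, the same for all $p$, and with $\delta:=\delta_0^N\in\Lambda$. Fact~\ref{fact:fill} gives a finite index normal subgroup $\Gamma_0$ with $\Gamma_0\cap\Gamma_p=P$. Replace $\Lambda$ by $\Lambda\cap\Gamma_0$. Then
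\[
\Lambda\cap P=P\cap\ker\psi=\langle\delta\rangle.
\]

Let $Y$ be the convex hull of the limit set of $\Lambda$; the group $\Lambda$ acts cocompactly on $Y\cap X$. Let $\varepsilon:\HH^3\to\{0,1\}$ be the indicator function of one component of $\HH^3\smallsetminus Y$, and fix $x_0\in X$. The $P$-translates of $Y$ lie over parallel strips, which a generator of $P/\langle\delta\rangle$ shifts by one. So for one of the two generators $\kappa$ of $\psi(P)$ the function
\begin{equation}\label{eq:local}
x\mapsto h(x)-\kappa\sum_{\pi\in P/\langle\delta\rangle}\big(\varepsilon(\pi^{-1}x)-\varepsilon(\pi^{-1}x_0)\big)
\end{equation}
is $P$-invariant. We fix the following:
\begin{itemize}
\item An upper bound $D_0$ for the diameters of pieces of orbits of duration at most $2|\kappa|$.
\item A closed, connected, $P$-invariant and $P$-cocompact neighborhood $U$ of $\partial B_p$ in $X$, whose interior contains every point of $X$ within distance $D_0$ of two distinct $P$-translates of $Y$. It exists because, by \eqref{eq:sep}, the Euclidean height of such points is bounded below.
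\item An upper bound $C_1$ for the oscillation of \eqref{eq:local} on $U$.
\end{itemize}

Two large parameters remain to be chosen, first $W$ and then $R$. Below, $O(1)$ denotes a quantity bounded independently of both.

\subsection{The elements $g_j$}
The orthogonal of $V^p$ for the Killing form is $(1-\alpha_p)V$. So, given a basis $(v_a)$ of $V^p$, the map $V^p\to V_{gp}$ is an isomorphism if and only if
\[
Q(g):=\det\langle v_a,gv_b\rangle\ne0.
\]
The polynomial $Q$ is not identically zero on $\SO_0(3,1)$. Indeed $e=\log\alpha_p$ is conjugate to the opposite nilpotent element $f$ of an $\mf{sl}_2$-triple, and $\ker e\cap{\rm im}\,f=0$ in any finite-dimensional representation. By Zariski density there is $\gamma_0\in\Gamma_0$ with $Q(\gamma_0)\neq0$. All the entries and coefficients involved lie in a finitely generated ring. Reducing modulo a maximal ideal that does not contain $Q(\gamma_0)$, we find a finite index normal subgroup $\Gamma_2<\Gamma_0$ such that $Q$ has no zero on $\gamma_0\Gamma_2$.

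Take $\gamma\in\gamma_0\Gamma_2$ with $\psi(\gamma)=W+O(1)$. For large $W$ the stable segments $\gamma I_j'$ are long. By Fact~\ref{fact:pA}(3) there are $g_j\in(\Gamma_2\cap\ker\psi)\gamma$ such that $g_jI'_j$ meets $I_j$. This gives Property~(3).

The points $g_jp$ and $g_j^{-1}p$ lie in the discs attached to $I_j$ and $I_j'$. Let $[x_j,y_j]$ be the common perpendicular from $B_p$ to $B_{g_jp}$. The points $x_j$ and $g_j^{-1}y_j$ stay in a fixed compact set, so
\begin{equation}\label{eq:W}
h(y_j)-h(x_j)=W+O(1).
\end{equation}
By Lemma~\ref{lem:flow}(1), $d(x_j,y_j)\to\infty$ as $W\to\infty$.

The isometric circles of the $g_j^{\pm1}$ are centered at the points $g_j^{\mp1}p$ and have radius less than $1$. By \eqref{eq:sep} their $P$-translates bound disjoint discs, so Klein's combination theorem gives Property~(2).

\subsection{A ping-pong argument}
Only finitely many double cosets $\langle\delta\rangle\gamma\langle\delta\rangle\subset\Lambda$ satisfy $d(B_p,\gamma B_p)<R$. By separability there is a finite index subgroup $\Lambda'<\Lambda$ containing $\delta$ such that $d(B_p,\gamma B_p)\ge R$ for all $\gamma\in\Lambda'\smallsetminus\langle\delta\rangle$. Put
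\[
J=\langle H,\Lambda'\rangle\qquad\text{and}\qquad R_0=\min\{R,d(x_1,y_1),\dots,d(x_s,y_s)\}.
\]

Consider the Bass--Serre tree of the abstract group
\[
(P*_{\langle\delta\rangle}\Lambda')*\langle g_1\rangle*\dots*\langle g_s\rangle,
\]
where the $g_j$ are loops at the vertex $P$ of the graph of groups. A \emph{cusp vertex} $\gamma P$ has a point $\gamma p$ and a horoball. A \emph{wall vertex} $\gamma\Lambda'$ has a \emph{wall} $\gamma Y$ and a limit set. The neighbors of the vertex $P$ correspond bijectively to the discs and strips of \eqref{eq:sep}.

Two cusp vertices $q,q'$ are \emph{consecutive} if they are adjacent, or distinct and adjacent to the same wall vertex. Their horoballs are then at distance $r\ge R_0$. A vertex $v\neq q$ is \emph{behind $q$} if the path from $q'$ to $v$ passes through $q$. Exchanging the roles of $q$ and $q'$ defines the vertices \emph{beyond $q'$}.

\begin{claim}\label{claim:pp}
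Normalize so that $q=\infty$, $q'=0$, and $\partial B_q$ is at height $1$. The point or limit set of a vertex behind $q$ lies in $\{|\zeta|\ge9\}\cup\{\infty\}$. That of a vertex beyond $q'$ lies in $\{|\zeta|\le e^{-r}/9\}$.
\end{claim}

\begin{proof}[Proof of the claim]
The two assertions are exchanged by $\zeta\mapsto e^{-r}/\zeta$. We prove the first by induction on the distance from $q$ to $v$. The path from $q$ to $v$ starts in a disc or strip other than the one containing $q'$, hence in $\{|\zeta|\ge10\}$. This settles the cases where $v$ is adjacent or consecutive to $q$. Otherwise $v$ is beyond a cusp vertex $q''$ consecutive to $q$, with $|q''|\ge10$. By induction its point or limit set is within $1/9$ of $q''$.
\end{proof}

In particular distinct cusp vertices have distinct points, and $J$ is isomorphic to the abstract group. The horoballs and walls of $q$ and of the vertices behind it lie outside the open half-ball of radius $1$ about $0$. By symmetry, those of $q'$ and of the vertices beyond it lie in the closed half-ball of radius $e^{-r}$. We deduce:
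\begin{enumerate}[(i)]
\item These two families are at distance at least $r$, and their walls miss the common perpendicular of $B_q$ and $B_{q'}$.
\item A geodesic from a cusp point of the first family to one of the second passes within distance $1$ of the two endpoints of this perpendicular, in order.
\end{enumerate}

\subsection{The class $\chi$}
Let $\mc K$ be the union of the $J$-translates of $U$, of $Y\cap X$, and of a path in $X$ from $x_j$ to $y_j$ for each $j$. Fact~\ref{fact:lerf} gives a finite index subgroup $\Gamma_1<\Gamma_0$ containing $J$, with $d(\mc K,\gamma\mc K)>R$ for $\gamma\in\Gamma_1\smallsetminus J$.

From now on the walls are indexed by $\Gamma_1/\Lambda'$. For $q=\gamma p\in S$ put $U_q=\gamma U$. If $R_0$ is large compared with $D_0$ and $U$, then (i) and the choice of $\Gamma_1$ give:
\begin{enumerate}[(a)]
\item For distinct $q,q'\in S$ we have $d(B_q,B_{q'})\ge R_0$. This distance is at least $R$ unless $q$ and $q'$ lie in the same $\Gamma_1$-translate of $Hp$.
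\item The only walls that meet $U$ are the $P$-translates of $Y$.
\item A piece of orbit of duration at most $2|\kappa|$ which avoids the interiors of all the $U_q$ meets at most one wall.
\end{enumerate}
For (c), note that two walls met by such a piece would have to be adjacent to the same cusp vertex, which contradicts the choice of $U$.

Define
\[
h_\chi(x):=h(x)-\kappa\sum_{\gamma\in\Gamma_1/\Lambda'}\big(\varepsilon(\gamma^{-1}x)-\varepsilon(\gamma^{-1}x_0)\big).
\]
The walls are locally finite in $X$, so the sum is finite and locally bounded. For $\gamma\in\Gamma_1$ the integer $\chi(\gamma):=h_\chi(\gamma x)-h_\chi(x)$ does not depend on $x$, and $\chi$ is a homomorphism. By (b), $\chi$ vanishes on $P$, and $h_\chi$ has oscillation at most $C_1$ on each $U_q$.

Every wall misses either $[x_j,y_j]$, by (i), or the chosen path from $x_j$ to $y_j$, by the choice of $\Gamma_1$. So the sum takes the same value at $x_j$ and at $y_j$, and \eqref{eq:W} gives
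\begin{equation}\label{eq:chi}
\chi(g_j)=W+O(1).
\end{equation}

\subsection{The end of the proof of Proposition~\ref{prop:class}}

{\bf Property (1)}. We decompose a piece of orbit $\{z\}\times[t_1,t_2]$, starting from $t_2$ and moving backwards. Move until some $U_q$ is met, and call this part an \emph{excursion}. Continue until the earliest time in $[t_1,t_2]$ at which the orbit is in the same $U_q$, and call this part a \emph{stay}. Repeat until $t_1$ is reached.

Across a stay, $h_\chi$ changes by at most $C_1$. By (c), an excursion of duration $l$ meets at most $1+l/(2|\kappa|)$ walls. So $h_\chi$ increases along it by at least $l/2-|\kappa|$. By (a), if $R_0$ is large, an excursion between two stays has duration at least $4(|\kappa|+C_1)$. Writing $L$ for the total duration of the excursions, we obtain
\begin{equation}\label{eq:gain}
h_\chi(z,t_2)-h_\chi(z,t_1)\ge L/4-2|\kappa|-C_1.
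\end{equation}
This proves the first assertion. If $z$ is on no unstable prong at a point of $S$, then by Lemma~\ref{lem:flow}(2) its backward orbit meets each $U_q$ during a bounded set of times. Hence $L$ is unbounded as $t_1\to-\infty$, and the second assertion follows.

{\bf Property (4)}. Positivity follows from \eqref{eq:chi}. Let $z$ be a connection from $q$ to $q'$ with $\ell(q')-\ell(q)\le\max_j\chi(g_j)$. Apply \eqref{eq:gain} to a piece of its orbit from $U_q$ to $U_{q'}$. We get $L\le4W+O(1)$. So the distance between the horoballs of two successive stays is bounded in terms of $W$ alone. We choose $R$ larger than this bound. By (a), after translating we may assume that $q,q'\in Hp$.

The path from $q$ to $q'$ in the tree then consists of $H$-translates of the edges $(p,g_jp)$. If one of them were traversed backwards, (ii) and \eqref{eq:W} would contradict Lemma~\ref{lem:flow}(3) for large $W$. So each edge raises the level by $W+O(1)$, and there is only one edge. Since there is at most one connection from $q$ to $q'$, the connection $z$ is short.\qed

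\section{Vanishing of interior cohomology}\label{sec:vanishing}

Fix the data of Proposition~\ref{prop:class} for one point $p$ in each $\Gamma_0$-orbit of parabolic points. In this section $V$ is complexified.

\subsection{The matrix of short connections}
Let $\Gamma'<\Gamma_0$ be a finite index normal subgroup contained in all the groups $\Gamma_1$. Let $\TT$ be the identity component of the group of characters $\Gamma'\to\C^*$ that are trivial on parabolic elements. It is an algebraic torus, invariant under conjugation by $\Gamma_0$.

Fix one of the sets $S$, and let $\eta\in\TT$. Let $\mc U_\eta$ be the space of families $(v_\sigma)$, indexed by the unstable prongs $\sigma$ at points $q\in S$, such that
\[
v_\sigma\in V^q\qquad\text{and}\qquad v_{\gamma\sigma}=\eta(\gamma)\,\gamma v_\sigma\quad(\gamma\in\Gamma').
\]
Define $\mc S_\eta$ in the same way, using stable prongs and the spaces $V_q$. These two spaces have the same finite dimension. Define
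\[
\mc B_\eta:\mc U_\eta\to\mc S_\eta,\qquad(\mc B_\eta v)_\tau=\sum_\sigma v_\sigma.
\]
Here $\sigma$ runs over the prongs that meet $\tau$ in a short connection, modulo the stabilizer of $\tau$ in $\Gamma'$. If $\tau$ is a prong at $q$, the sum is well defined in $V_q$.

\begin{lemma}\label{lem:invertible}
One can choose $\Gamma'$ so that, for each $S$, the map $\mc B_\eta$ is invertible for some $\eta\in\TT$.
\end{lemma}

\begin{proof}
Apply Fact~\ref{fact:fill} to $\Gamma_0$ and the groups $H$, with a new integer $N$ so divisible that $\Gamma_0(N)$ lies in every $\Gamma_1$. Choose a finite index normal subgroup $\Gamma_*<\Gamma_0$, lying between $\Gamma_0(N)$ and every $\Gamma_1$, such that $\Gamma_*/\Gamma_0(N)$ is compact special. Fix one $S$ and put $H_*=H\cap\Gamma_*$.

The short connections between points of $Hp$ are the oriented edges of a tree with vertex set $Hp$. Form a finite bipartite multigraph whose vertices are the $H_*$-orbits of prongs at points of $Hp$, and whose edges are the $H_*$-orbits of short connections. The stabilizer in $H$ of a prong acts simply transitively on the short connections lying on it, and meets $H_*$ in a subgroup of index $N$. So the multigraph is $N$-regular, and it has a perfect matching.

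Define $b:Hp\to\Z$ by requiring that $b(p)=0$, that $b$ is constant along the edges of the tree that belong to the matching, and that it increases by $1$ along the other edges. Then $\varphi(\gamma)=b(\gamma p)$ is a homomorphism $H_*\to\Z$. It vanishes on the elements that fix a vertex, hence on $H\cap\Gamma_0(N)$. By the retraction in Fact~\ref{fact:fill}, it extends to a homomorphism $\varphi$ defined on a finite index subgroup of $\Gamma_*$ containing $\Gamma_0(N)$, and vanishing on $\Gamma_0(N)$.

Let $\Gamma'$ be the normal core in $\Gamma_0$ of the intersection of these subgroups over all $S$. The groups $\Gamma_0(N)<\Gamma'<\Gamma_*$ have the same parabolic elements. Thus $y^\varphi\in\TT$ for all $y\in\C^*$, and the matching lifts to a perfect matching of the $(H\cap\Gamma')$-orbits of prongs.

The map $\mc B_\eta$ is block diagonal, with one block for each $\Gamma'$-orbit of translates $\gamma Hp$, $\gamma\in\Gamma_1$. The determinant of each block is a regular function on $\TT$. Consider the block of $Hp$ for $\eta=y^\varphi$, and rescale the coordinates at each point $q$ by $y^{b(q)}$. The connections of the matching now have coefficient $1$, and the others have coefficient $y^{-1}$. As $y\to\infty$ the block converges to a direct sum of translates of the maps $V^p\to V_{g_jp}$, which are isomorphisms. So its determinant is not identically zero. By conjugation the same holds for each of the other blocks. Since $\TT$ is irreducible, some $\eta$ works for all of them.
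\end{proof}

We fix such a $\Gamma'$ and put $M_0=X/\Gamma'$.

\subsection{Pushing a class along the flow}

\begin{prop}\label{prop:vanish}
Let $\chi:\Gamma'\to\Z$ be non-zero and let $\eta\in\TT$. Assume one of the following:
\begin{enumerate}[(A)]
\item $\chi$ is the restriction of a class from Proposition~\ref{prop:class}, and $\mc B_\eta$ is invertible.
\item $\chi$ admits a locally bounded equivariant function $h_\chi$ satisfying Property~(1) of Proposition~\ref{prop:class} with $S=\emptyset$.
\end{enumerate}
Then $H^1_!(M_0;V\otimes\eta t^\chi)=0$ for all but finitely many $t\in\C^*$.
\end{prop}

\begin{proof}
Put $K=\ker\chi$, $\hat M=X/K$ and $E=V\otimes\eta$. Let $\omega$ be a closed $E$-valued 1-form with compact support in the interior of $\hat M$. We first prove that $\omega$ is exact.

Let $f:X\to E$ be a primitive of the lift of $\omega$. It satisfies $f(\gamma x)=\gamma f(x)+u(\gamma)$ for a cocycle $u:K\to E$. It is locally constant outside a closed set on which $h_\chi$ is bounded.

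Call $z\in O$ \emph{generic} if it is on no unstable prong at a point of $S$. Generic points are dense. For such $z$, the function $f(z,t)$ is constant for very negative $t$; call its value $f_\infty(z)$. Then
\begin{equation}\label{eq:equiv}
f_\infty(\gamma z)=\gamma f_\infty(z)+u(\gamma)\qquad(\gamma\in K).
\end{equation}
Let $\mc D\subset O$ be the set of points that have no neighborhood on whose generic points $f_\infty$ is constant. It is closed and $K$-invariant. Passing to limits from generic points, we view $f_\infty$ as a locally constant function on $O\smallsetminus\mc D$.

\begin{claim}\label{claim:D}
The set $\mc D$ is contained in the union of the unstable prongs at points of $S$ whose levels are bounded below.
\end{claim}

\begin{proof}[Proof of the claim]
By cocompactness $h_\chi$ has bounded oscillation on unit balls, and it is coarsely increasing along orbits. So if $h_\chi(z,t)$ is below a fixed constant for some $t$, there is a connected neighborhood $O'$ of $z$ such that $O'\times(-\infty,t]$ misses the support of $df$. Then $z\notin\mc D$. For generic $z$ this applies to every very negative $t$. If $z$ is on an unstable prong at $q\in S$, then for very negative $t$ the difference $h_\chi(z,t)-\ell(q)$ is uniformly bounded. The claim follows.
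\end{proof}

\begin{claim}
The set $\mc D$ is empty.
\end{claim}

\begin{proof}[Proof of the claim]
In case (B) this is Claim~\ref{claim:D}. Consider case (A). For an unstable prong $\sigma\in\Gamma_1\sigma_j$ at $q\in S$, put $a(\sigma)=\ell(q)+\chi(g_j)$. By Property~(4) of Proposition~\ref{prop:class}, if $\sigma$ meets a stable prong at $q'\in S$, then
\begin{equation}\label{eq:arrival}
\ell(q')\ge a(\sigma),\text{ with equality exactly when the connection is short.}
\end{equation}
Suppose that $\mc D\neq\emptyset$, and let $n$ be the least value of $a(\sigma)$ over the prongs $\sigma$ that meet $\mc D$. By \eqref{eq:arrival}, the stable prongs at points of level less than $n$ miss $\mc D$.

Let $\sigma$ be any unstable prong with $a(\sigma)=n$, at a point $q$. Let $\alpha\in K$ generate its stabilizer in $\Gamma'$, and let $\tau^\pm$ be the two adjacent stable prongs. As $\ell(q)<n$, the function $f_\infty$ has constant values $f^\pm$ on $\tau^\pm$. By \eqref{eq:equiv}, $f^\pm=\alpha f^\pm+u(\alpha)$. Hence $f_\infty=f^\pm$ on an $\alpha$-invariant neighborhood of $\tau^\pm$. By Fact~\ref{fact:pA}(2), near any point of $\sigma$ we have $f_\infty=f^+$ on one side and $f_\infty=f^-$ on the other. The \emph{jump}
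\[
v_\sigma:=f^+-f^-
\]
lies in $V^q$ and depends $K$-equivariantly on $\sigma$. If it vanishes, $\sigma$ misses $\mc D$.

Now let $\tau$ be a stable prong at a point $q'\in S$ of level $n$, and let $\alpha'\in K$ generate its stabilizer in $\Gamma'$. The primitive $f$ is constant on $\partial B_{q'}$, so $u(\alpha')\in(1-\alpha')E$. For $z\in\tau\smallsetminus\mc D$ we get from \eqref{eq:equiv}
\[
f_\infty(\alpha'z)-f_\infty(z)\in(1-\alpha')E.
\]
By \eqref{eq:arrival}, $\tau\cap\mc D$ consists of short connections. The short connections on $\tau$ form one orbit of a cyclic group preserving the orientation of $O$, so they are discrete and have the same sign of crossing. Thus the left-hand side is, up to sign, the sum of the jumps $v_\sigma$ over the short connections between $z$ and $\alpha'z$. This sum is therefore zero in $V_{q'}$.

The group $K$ is the stabilizer of the level $n$ in $\Gamma'$. So the family $(v_\sigma)_{a(\sigma)=n}$ extends, by equivariance and then by zero, to an element of $\mc U_\eta$. We have just shown that this element is in the kernel of $\mc B_\eta$. Hence all the jumps vanish, which contradicts the choice of $n$.
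\end{proof}

So $f_\infty$ is constant on $O$. By \eqref{eq:equiv}, $u$ is a coboundary, and $\omega$ is exact.

To conclude, we may divide $\chi$ by an integer so that it is onto. The cochains of $M_0$ with coefficients in $E[t^{\pm1}]$ are the compactly supported cochains of $\hat M$ with coefficients in $E$. By what we proved, the image of
\[
H^1(M_0,\partial M_0;E[t^{\pm1}])\to H^1(M_0;E[t^{\pm1}])
\]
lies in the kernel of $H^1_c(\hat M;E)\to H^1(\hat M;E)$. As $\hat M$ has two ends, this kernel has dimension at most $2\dim E$ over $\C$, so it is a torsion module. The displayed map therefore vanishes over $\C(t)$. Its specializations then vanish for all but finitely many $t$, and their images are the interior cohomology groups.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:C}}
By Fact~\ref{fact:lerf} we may assume that $M$ fibers, and use the notation above. Each $\Gamma_1$ contains the full stabilizer of $p$ in $\Gamma_0$. Hence the $\Gamma_0$-translates of the sets $S$ form a \emph{partition} $S_1,\dots,S_r$ of the set of parabolic points. Each $S_i$ is $\Gamma'$-invariant, and by conjugation it has a class $\chi_i:\Gamma'\to\Z$ to which case (A) of Proposition~\ref{prop:vanish} applies.

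If $q\notin S_i$ and $\alpha\in\Gamma'$ is a positive power of $\alpha_q$, then $\chi_i(\alpha)>0$. Indeed, the backward orbit of a point on an unstable prong at $q$ stays at bounded distance from the sequence $\alpha^{-k}x_0$, and $h_{\chi_i}$ tends to $-\infty$ along it.

For non-empty $I\subset\{1,\dots,r\}$, let $\TT_I$ be the torus of characters $\eta\prod_{i\in I}t_i^{\chi_i}$, where $\eta\in\TT$ and $t_i\in\C^*$.

\begin{claim}
There is a non-zero regular function $\Delta_I$ on $\TT_I$, with algebraic coefficients, such that $H^1_!(M_0;V\otimes\xi)=0$ whenever $\Delta_I(\xi)\ne0$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $k(\xi)$ be the number of cusps of $M_0$ on which $\xi$ is trivial, and let $k_I$ be its minimum on $\TT_I$. The exact sequence of the pair gives
\[
\dim H^1(M_0,\partial M_0;V\otimes\xi)=\dim H^1_!(M_0;V\otimes\xi)+k(\xi).
\]
The left-hand side equals $k_I$ at some point of $\TT_I$. If $I=\{i\}$, take $\eta t^{\chi_i}$ for generic $t$ and use case (A); this character is trivial only on the cusps of $S_i$, where all of $\TT_I$ is trivial. If $|I|\ge2$, put $\chi=\sum_{i\in I}\chi_i$. The $S_i$ are disjoint, so $\chi$ is non-zero on every cusp, and $\sum_{i\in I}h_{\chi_i}$ satisfies (B). Take $t^\chi$ for generic $t$.

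The left-hand side is at most $k_I$ wherever suitable minors of the coboundary maps do not vanish, and there the interior cohomology is zero. These minors can be taken with algebraic coefficients, because the representation of $\Gamma$ on $V$ is defined over a number field.
\end{proof}

Choose non-zero classes $\nu_i:\Gamma'\to\Z$, with $t^{\nu_i}\in\TT_{\{i\}}$ for all $t$, such that the Laurent polynomials
\[
\Delta_I\Big(\prod_{i\in I}t_i^{\nu_i}\Big)
\]
are all non-zero. It suffices to pull the $\Delta_I$ back to $\prod_{i\in I}\TT_{\{i\}}$, and to take $\nu_i$ separating the finitely many monomials on $\TT_{\{i\}}$ that occur. Note that $\nu_i$ vanishes on the cusps of $S_i$.

Each of these polynomials divides a non-zero Laurent polynomial with rational coefficients. Take distinct large primes $p_1,\dots,p_r$, with $p_i$ not dividing $\nu_i$. If $\zeta_i\neq1$ is a root of unity of $p_i$-power order, the fields $\mathbb Q(\zeta_i)$ are linearly disjoint, of degree at least $p_i-1$. So for large primes none of our polynomials vanishes at $(\zeta_i)_{i\in I}$.

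Let $M_n\to M_0$ be the regular cover defined by the surjection
\[
(\nu_1,\dots,\nu_r):\Gamma'\to\textstyle\prod_i\Z/p_i^n.
\]
Then $H^1_!(M_n;V)$ is the sum of the spaces $H^1_!(M_0;V\otimes\xi)$ over the characters $\xi$ of the deck group. Only the trivial character contributes, which proves (1). A boundary torus of $M_{n+1}$ coming from $S_i$ is moved by every deck transformation with non-zero $i$-th coordinate, which proves (2).\qed

\section{Opening the cusps}\label{sec:deform}

From now on $V$ is real again.

\subsection{A family of cusp groups}
Write $\R^4=\R e_0\oplus\C\oplus\R e_\infty$, with the Lorentzian form $|\zeta|^2-2x_0x_\infty$, and put $\langle z,\zeta\rangle={\rm Re}(z\bar\zeta)$. For $c,z\in\C$ define $\mathsf X_c(z)\in\mf g$ by
\[
e_0\mapsto z,\qquad\zeta\mapsto\overline{cz\zeta}+\langle z,\zeta\rangle(e_\infty+|c|^2e_0),\qquad e_\infty\mapsto|c|^2z.
\]
Direct computation shows the following.
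\begin{itemize}
\item For fixed $c$ the matrices $\mathsf X_c(z)$ commute, and $\theta\mathsf X_c=\mathsf X_{-c}$.
\item The group $\exp\mathsf X_0(\C)$ is the group of parabolic translations fixing $e_\infty$.
\item For $c\ne0$ the $\mathsf X_c(z)$ are simultaneously diagonalizable over $\R$. The weights are $0$ and the three forms $z\mapsto2{\rm Re}(az)$ with $a^3=|c|^2c$.
\end{itemize}

A representation of $\Z^2$ has \emph{type $c$} if it is conjugate to $\exp\circ\,\mathsf X_c\circ\iota$ for some lattice embedding $\iota:\Z^2\to\C$. The hyperbolic holonomy of a boundary torus $T$ has type $0$. Varying $c$ and $\iota$ gives classes in $H^1(T;V)$ and in $H^1(T;\mf h)$ respectively.

\begin{lemma}\label{lem:slice}
The variation of $c$ gives an isomorphism $\C\simeq H^1(T;V)$. The variations of $\iota$, over all boundary tori, span a complement of the image of $H^1(M;\mf h)$ in $H^1(\partial M;\mf h)$.
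\end{lemma}

\begin{proof}
Suppose that the cocycle given by $c$ is the coboundary of some $v\in V$. Both are polynomial in $z$, so they agree on all of $\C$. Compare the terms linear in $z$, on the block $\C\to\C$. This gives $\overline{cz\zeta}=\langle a,\zeta\rangle z+\langle z,\zeta\rangle b$ for some $a,b\in\C$. The right-hand side has no term in $\bar z\bar\zeta$, so $c=0$. The first assertion follows by dimension.

The variations of $\iota$ are the homomorphisms $\Z^2\to\mathsf X_0(\C)$, and the coboundaries among them are the complex multiples of $\iota$. So they span half of $H^1(T;\mf h)$. They restrict to zero in each $H^1(\langle\mu\rangle;\mf h)$, because $\mathsf X_0(\C)\subset(1-\mu)\mf h$. Now apply Fact~\ref{fact:rigid}.
\end{proof}

\subsection{The obstruction map}

\begin{prop}\label{prop:kur}
Let $M_0\leftarrow M_1\leftarrow\cdots$ be a tower of finite regular covers of $M_0$, possibly constant, with $\dim H^1_!(M_n;V)=m$ for all $n$. Put $E_n=H^1(M_n;V)$, so that $E_0\subset E_1\subset\cdots$. There are analytic germs at the origin
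\[
\Psi_n:E_n\to\R^m\qquad\text{and}\qquad c_T:E_n\to\C\quad(T\subset\partial M_n)
\]
with the following properties:
\begin{enumerate}
\item $\Psi_n$ is odd and invariant under the deck group, and $\Psi_{n+1}|_{E_n}=\Psi_n$.
\item The differential of $c_T$ at $0$ is the restriction $E_n\to H^1(T;V)\simeq\C$.
\item Each small zero $x$ of $\Psi_n$ determines $\rho_x:\pi_1(M_n)\to\SL_4(\R)$, whose restriction to each $T$ has type $c_T(x)$. These representations depend continuously on $x$ and are pairwise non-conjugate. Moreover $\rho_0$ is the hyperbolic holonomy and $\rho_{-x}=\theta\circ\rho_x$.
\end{enumerate}
\end{prop}

\begin{proof}
Triangulate $M_0$, order its vertices, and lift these data to $M_n$. A \emph{connection} assigns an element $g_e\in\SL_4(\R)$ to each edge. Represent the hyperbolic holonomy on $M_0$ by a flat connection $g^0$ with values in $\SO_0(3,1)$, such that $g^0_e=\exp\mathsf X_0(z^0_e)$ on $\partial M_0$ for a $\C$-valued 1-cocycle $z^0$. Lift it to $M_n$. Consider the vector space
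\[
\mc A_n=C^1(M_n,\partial M_n;\mf g)\oplus\bigoplus_{T}\big(Z^1(T;\C)\oplus\C\big).
\]
A point $(a,z,c)\in\mc A_n$ defines the connection equal to $\exp(a_e)g^0_e$ on edges not in the boundary, and to $\exp\mathsf X_{c_T}(z^0_e+z_e)$ on the edges of $T$. It is flat on $\partial M_n$. The logarithms of its holonomies around triangles define an analytic germ
\[
\Phi:\mc A_n\to C^2(M_n,\partial M_n;\mf g),\qquad\Phi(0)=0.
\]
This germ is equivariant under the deck group and under $\theta$, which acts by $(a,z,c)\mapsto(\theta a,z,-c)$. Give all these spaces the inner products obtained from a $\theta$-invariant inner product on $\mf g$ by summing over cells and dividing by the degree of the cover. (The coordinate $c_T$ is counted once for each vertex of $T$.) Pull-back then identifies level $n$ isometrically with the invariants of level $n+1$ under the deck group of $M_{n+1}\to M_n$.

The differential $\Phi'$ of $\Phi$ at $0$ is the coboundary of the variation of the connection. So it takes values in the space $Z^2$ of relative cocycles, and we have an orthogonal decomposition
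\[
C^2(M_n,\partial M_n;\mf g)={\rm im}\,\Phi'\oplus\mc H_n\oplus(Z^2)^\perp.
\]
Here $\mc H_n\simeq Z^2/{\rm im}\,\Phi'$ is the quotient of $H^2(M_n,\partial M_n;\mf g)$ by the image of the variations of $c$ and $\iota$. By Lemma~\ref{lem:slice} this image is the whole image of $H^1(\partial M_n;\mf g)$, so $\mc H_n\simeq H^2_!(M_n;\mf g)$. By Fact~\ref{fact:rigid} and duality, this space is $H^2_!(M_n;V)$ and has dimension $m$. Thus $\theta$ acts on it by $-1$. It contains the pull-back of $\mc H_0$, so $\mc H_n=\mc H_0\simeq\R^m$, with trivial action of the deck group.

By Lemma~\ref{lem:slice} again, the $(-1)$-eigenspace of $\theta$ in $\ker\Phi'$ maps onto $H^1(M_n;V)$. Identify $E_n$ with the orthogonal complement of the kernel of this map. By the implicit function theorem, for small $x\in E_n$ there is a unique small $y(x)\in(\ker\Phi')^\perp$ such that $\Phi(x+y(x))$ has no component in ${\rm im}\,\Phi'$. It is analytic, and $y(x)=O(|x|^2)$. Let $\Psi_n(x)$ be the component of $\Phi(x+y(x))$ in $\mc H_n$, and let $c_T(x)$ be the $c_T$-coordinate of $x+y(x)$. Properties (1) and (2) follow from equivariance and uniqueness.

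If $\Psi_n(x)=0$, the curvature $\phi=\Phi(x+y(x))$ lies in $(Z^2)^\perp$. The holonomies around the four faces of a tetrahedron satisfy the Bianchi identity. It has the form $\mf b(g,\phi)=0$, where $\mf b$ is analytic, $\mf b(g,0)=0$, and the derivative of $\mf b$ in $\phi$ at $(g^0,0)$ is the coboundary. The coboundary is injective on $(Z^2)^\perp$, so $\phi=0$ for small $x$. The connection is therefore flat, and we let $\rho_x$ be its holonomy.

Finally, the connections $x+y(x)$ form a submanifold whose tangent space at $g^0$ contains no non-zero coboundary. Since $\rho_0$ is absolutely irreducible, the gauge group modulo its constant central elements acts freely and properly near the orbit of $g^0$. So distinct small $x$ give non-conjugate representations.
\end{proof}

\subsection{Odd equations in a tower}

\begin{lemma}\label{lem:tower}
Let $E_0\subset E_1\subset\cdots$ be finite-dimensional real vector spaces. Let $\Psi_n:E_n\to\R^m$ be odd analytic germs with $\Psi_{n+1}|_{E_n}=\Psi_n$, and let $Z_n$ be their zero sets. Then there are an index $n$, a subspace $A\subset E_n$, and points $x\in Z_n$ arbitrarily close to $0$, such that near $x$ the set $Z_{n+1}$ is an analytic submanifold whose tangent space is complementary to $A$.
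\end{lemma}

\begin{proof}
Put $E=\bigcup_nE_n$. For a subspace $B\subset E$, let $\mc R(B)$ be the ring of compatible sequences of real analytic germs on the spaces $B\cap E_n$. It is an integral domain.

Weierstrass preparation and division hold in these rings. Indeed, let $0\ne f\in\mc R(B)$ vanish at the origin. It is not identically zero on some line $\R e$; write $B=\R e\oplus B'$. The usual theorems apply at each large level, and by uniqueness their outputs are compatible. In particular $\mc R(B)/(f)$ is a finite $\mc R(B')$-module.

Let $\mf a\subset\mc R(E)$ be the ideal of elements that vanish on all the germs $Z_n$. It is a proper radical ideal. Consider the decompositions $E=A\oplus B$, with $A$ finite-dimensional, such that $\mc R(E)/\mf a$ is a finite $\mc R(B)$-module. One example is $A=0$. For any such decomposition, each coordinate $y_i$ on $A$ is integral over $\mc R(B)$ modulo $\mf a$. So $\mf a$ contains a Weierstrass polynomial $W_i\in\mc R(B)[y_i]$. Its restriction to $A$ is a power of $y_i$, so $0$ is an isolated zero of $\Psi_n|_A$. By the Borsuk--Ulam theorem, $\dim A\le m$.

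Take a decomposition with $\dim A$ maximal. Then $\mf a\cap\mc R(B)=0$, since a non-zero element of this intersection would allow us to enlarge $A$. Let $\mc F$ be the fraction field of $\mc R(B)$. The algebra $(\mc R(E)/\mf a)\otimes\mc F$ is non-zero, reduced and finite-dimensional. By division by the $W_i$, it is generated by the $y_i$. By the primitive element theorem it equals $\mc F[u]/(\Pi)$, where $u$ is a real linear combination of the $y_i$ and $\Pi$ is monic and square-free. Write $y_i=Q_i(u)$ in this algebra.

Choose $0\ne\varrho\in\mc R(B)$ such that, after inverting $\varrho$, the coefficients of $\Pi$ and of the $Q_i$ are defined, the discriminant of $\Pi$ is invertible, and the relations
\begin{equation}\label{eq:param}
\Pi(u)=0,\qquad y_i=Q_i(u)
\end{equation}
hold modulo $\mf a$.

For each large $n$, near $0$ and on $\{\varrho\ne0\}$, the set $Z_n$ is defined by \eqref{eq:param}. One inclusion is clear. For the other, each component of $\Psi$ is congruent modulo the $W_i$ to a polynomial in the $y_i$ over $\mc R(B)$. These polynomials and the $W_i$ belong to $\mf a$, so they become multiples of $\Pi$ after substituting $y_i=Q_i(u)$. Hence they vanish wherever \eqref{eq:param} holds.

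Since the roots of $\Pi$ are simple on $\{\varrho\neq0\}$, the set $Z_n\cap\{\varrho\ne0\}$ is locally an analytic graph over $B\cap E_n$. Finally $\varrho\notin\mf a$. So for large $n$ there are points $x\in Z_n$ arbitrarily close to $0$ with $\varrho(x)\ne0$.
\end{proof}

\begin{prop}\label{prop:open}
For the tower of Theorem~\ref{thm:C} there is an index $n$ such that $\Psi_{n+1}$ has zeros, arbitrarily close to $0$, at which $c_T\ne0$ for every $T\subset\partial M_{n+1}$.
\end{prop}

\begin{proof}
Take $n$ and $A$ from Lemma~\ref{lem:tower}. Let $G$ be the deck group of $M_{n+1}\to M_n$, and let $E'\subset E_{n+1}$ be the span of the vectors $\gamma v-v$ with $\gamma\in G$.

We claim that $E'$ restricts non-trivially to each boundary torus $T$. Suppose not. Choose $\gamma\in G$ moving $T$, and $0\ne a\in H^1(T;V)$. Then $a$ is orthogonal to the restrictions of all the $\gamma v-v$. So $\gamma^{-1}a-a$ is orthogonal to the image of $E_{n+1}$ in $H^1(\partial M_{n+1};V)$. This image is Lagrangian, so $\gamma^{-1}a-a$ is the restriction of some $v\in E_{n+1}$. Subtracting its $G$-average, we may take $v\in E'$. But $v$ restricts to $-a\neq0$ on $T$, a contradiction.

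Thus $dc_T|_{E'}\neq0$ at the origin, and hence nearby, for every $T$. Take a small point $x\in Z_n$ given by Lemma~\ref{lem:tower}. The group $G$ fixes $x$ and preserves $Z_{n+1}$. It acts trivially on $E_{n+1}/T_xZ_{n+1}\simeq A$, so $E'\subset T_xZ_{n+1}$. Therefore each $c_T$ is non-constant on the analytic manifold $Z_{n+1}$ near $x$, and its zero set there is nowhere dense.
\end{proof}

\section{Totally geodesic boundary and doubles}\label{sec:main}

\subsection{From representations to projective structures}
We need two known results.

\begin{fact}[{Cooper--Long--Tillmann \cite[Th.\,0.2]{CLT18}}]\label{fact:CLT}
Let $M$ be a cusped hyperbolic manifold. Let $\rho:\pi_1(M)\to\SL_4(\R)$ be close enough to the hyperbolic holonomy, and suppose that the image of each peripheral subgroup is triangularizable over $\R$. Then $\rho$ is the holonomy of a convex projective structure on ${\rm int}(M)$ whose ends are generalized cusps.
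\end{fact}

A totally geodesic boundary torus is \emph{principal} if it admits a convex thickening \cite{BDL18}.

\begin{fact}[{Ballas--Danciger--Lee \cite[Th.\,1.4]{BDL18}}]\label{fact:glue}
The double of a compact convex projective 3-manifold whose boundary consists of principal totally geodesic tori admits a convex projective structure.
\end{fact}

The next step is carried out in \cite[\S5]{BDL18} for the deformations considered there. We give the argument to make clear that it does not use rigidity.

\begin{lemma}\label{lem:boundary}
In Fact~\ref{fact:CLT}, suppose that the restriction of $\rho$ to each boundary torus has non-zero type. Then $\rho$ is the holonomy of a convex projective structure on $M$ with principal totally geodesic boundary.
\end{lemma}

\begin{proof}
Write ${\rm int}(M)=\Omega/\rho(\pi_1(M))$, with disjoint generalized cusps. Let $\mc C\subset\Omega$ be a lift of one of them, with stabilizer $P$ and strictly convex boundary surface $\Sigma$. Diagonalize $P$ in coordinates $x_1,\dots,x_4$, with $x_4$ of weight zero.

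Each of the first three weights is strictly the largest on some element of $P$, and strictly the smallest on its inverse. Iterating these elements on a generic plane disjoint from $\overline\Omega$ shows that the planes $\{x_i=0\}$, $i\le3$, miss $\Omega$. So we may assume that $\Omega\subset\{x_1,x_2,x_3>0\}$. Iterating them on a point of $\mc C$ shows that $\overline{\mc C}$ contains the triangle
\[
\Delta=\{x_1,x_2,x_3>0,\ x_4=0\}.
\]

The surface $\Sigma$ misses $\Delta$. Otherwise a supporting plane of $\mc C$ at a common point would contain $\Delta$, and $\Sigma$ would contain a segment. So we may assume that $\Sigma\subset\{x_4>0\}$. In the chart $x_1+x_2+x_3=1$, the supremum of $x_4$ on $\overline{\mc C}$ over a point of $\Delta$ is a concave function of that point. As $\Sigma\neq\emptyset$, this function is finite and positive. Its graph contains $\Sigma$ as a subset which is open and, by cocompactness, closed. So $\Sigma$ is the whole graph, and the region between $\Delta$ and $\Sigma$ has quotient $T^2\times[0,1]$.

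If $\Omega\cap\{x_4\le0\}$ is non-empty, it is connected, meets $\Delta$, and misses $\Sigma$. It is then contained in $\mc C$. Remove these sets for all the lifts $\mc C$, and add the triangles $\Delta$. The result is a properly convex set whose quotient is $M$, with totally geodesic boundary.

This set is contained in the tetrahedron with base $\Delta$ and apex the fourth fixed point of $P$; this is the Containment Condition of \cite[\S7.3]{BV}. Hence adding the image of the region between $\Delta$ and $\Sigma$ under $x_4\mapsto-x_4$ gives a $P$-invariant convex thickening along $\Delta$.
\end{proof}

\subsection{The proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take the tower of Theorem~\ref{thm:C}, and let $M'=M_{n+1}$ with $n$ as in Proposition~\ref{prop:open}. By Proposition~\ref{prop:kur}, the hyperbolic holonomy of $M'$ is a limit of representations of non-zero type on every boundary torus. Lemma~\ref{lem:boundary} gives the structures on $M'$, and Fact~\ref{fact:glue} gives the one on $DM'$.
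\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:A}]
If $M$ is a cusped hyperbolic manifold, the two copies of $M'$ are the JSJ pieces of $DM'$, and Benoist's decomposition is the JSJ decomposition \cite{Be06}. The structure is indecomposable, since the holonomy of $M'$ is already strongly irreducible. Conversely, the pieces of Benoist's decomposition are hyperbolic of finite volume. By Thurston's hyperbolization theorem, so is any orientable manifold that one of them finitely covers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Apply Proposition~\ref{prop:kur} to the constant tower $M_n=M$, and let $Z$ be the zero set of $\Psi_0:\R^{m+k}\to\R^m$. If $\dim Z<k$, a generic linear subspace of dimension $m+1$ meets $Z$ only at the origin. This contradicts the Borsuk--Ulam theorem, so $\dim Z\ge k$.

Representations of type $c$ are triangularizable over $\R$ for every $c$, so Fact~\ref{fact:CLT} applies to $\rho_x$ for all small $x\in Z$. If $\rho_x$ is conjugate into $\SO(3,1)$, then it is conjugate to $\theta\circ\rho_x=\rho_{-x}$, and so $x=0$.
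\end{proof}

\end{document}
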